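# Sturm counts for knot groups: the Enhanced Riley Conjecture and left-orderability for alternating knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Enhanced Riley Conjecture of Dunfield and Rasmussen. We also prove that r-surgery on a two-bridge knot of signature σ < 0 has left-orderable fundamental group for every r < |σ| − 1, as they expected. We then establish a Sturm-type theorem for arbitrary knots. It gives left-orderability of all surgeries of slope r < 1 on every nontrivial positive alternating knot, and of all large cyclic branched covers of every prime alternating knot with nonconstant signature function.

## 1. Introduction

Let K ⊂ S³ be a knot with meridian μ, longitude λ, Alexander polynomial Δ and Seifert matrix V. For ω = e^{iθ} with Δ(ω) ≠ 0, let σ_K(θ) be the signature of

$$H(\theta)=(1-\omega)V+(1-\bar\omega)V^T .$$

Put σ = σ_K(π). The right-handed trefoil has σ = −2. We call a 3-manifold *orderable* if its fundamental group is left-orderable. The L-space conjecture [BGW] predicts that an irreducible rational homology sphere is orderable exactly when it is not an L-space.

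### Previous results

Gordon [G2] proved Riley's conjecture that a two-bridge knot has at least |σ|/2 real parabolic representations. He placed the Riley polynomial at the end of a generalized Sturm sequence, whose sign variations at the two ends of the real line differ by |σ|/2.

Dunfield and Rasmussen [DR] studied *small* knots, those whose exteriors contain no closed essential surface. For these they defined a signed count h(K) of irreducible SL₂ℝ characters with tr μ = 2, and showed that h(K) = −σ/2 for small alternating knots.

Each such character comes from two SL₂ℝ-conjugacy classes, on which the lifted longitude has translation numbers k and −k. Weighting the character by t^k + t^{−k} refines the count to the *extended Lin invariant* h̃(K) ∈ ℤ[t^{±1}]. Their Enhanced Riley Conjecture [DR, §17] is a formula for h̃ of a two-bridge knot.

The best general results I know on the questions treated here are the following.

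* **Two-bridge surgeries.** If σ ≠ 0, the surgeries are orderable for all slopes in (−∞, 1) or for all slopes in (−1, ∞) [DR]. Dunfield and Rasmussen expected that the endpoint 1 could be improved to |σ| − 1. Double twist knots were treated earlier in [Ga, KTT].
* **Other surgeries.** A simple root of Δ on the unit circle gives an unspecified interval of orderable slopes around 0 [CD, HZ]. Unbounded intervals are known for small knots with deg h̃ > 0 [DR], and for particular families such as odd pretzel knots [KT] and certain knots with Conway spheres [W].
* **Branched covers.** If K is small and σ_K is nonconstant, the cyclic branched cover Σ_n(K) is orderable for all large n [DR].
* **Existence of representations.** Reid asked whether every nontrivial knot group has an irreducible SL₂ℝ representation. This holds for small knots with σ_K nonconstant [DR]. It also holds when Δ has a root of odd order on the unit circle [Liu].

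### New results

**Theorem A (Enhanced Riley Conjecture).** *For every two-bridge knot,*

$$\tilde h(K)=-\,\frac{t^{\sigma}-t^{-\sigma}}{t-t^{-1}} .$$

**Theorem B.** *The surgery S³_r(K), r ∈ ℚ, is orderable in each of the following cases.*

1. *K is a two-bridge knot with σ < 0, and r < |σ| − 1.*
2. *K is nontrivial and has an alternating diagram with all crossings positive, and r < 1.*

The bound in (1) is the best possible in terms of σ. Indeed, no surgery of slope r ≥ n − 2 on the torus knot T(2,n) is orderable [BGW]. Up to mirror image, (2) covers all nontrivial special alternating knots. The L-space conjecture predicts further orderable slopes when K is not a torus knot, and we do not obtain those.

**Theorem C.** *Let K be any alternating knot. Let 0 < θ < π satisfy Δ(e^{iθ}) ≠ 0 and σ_K(θ) ≠ σ. Then the knot group has an irreducible SL₂ℝ representation with tr μ = 2cos(θ/2). If moreover K is prime and e^{inθ} = 1, then Σ_n(K) is orderable.*

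*In particular, if K is prime and alternating and σ_K is nonconstant, then Σ_n(K) is orderable for all large n.*

**Theorem D.** *Let K be any knot, and suppose that σ_K jumps at θ₀. Then the abelian SO(2) representation with tr μ = 2cos(θ₀/2) is the limit of a path of irreducible SL₂ℝ representations.*

Thus Reid's question has a positive answer for every knot with nonconstant signature function. This contains both cases above, since σ_K jumps at every root of odd order.

### Method

The starting point is Gordon's idea that a Sturm count of representations can be evaluated at the ends of the parameter space, where it is a signature. A Sturm count measures the turning of an angle. In §3 we construct a Sturm sequence whose angle, at each root, *equals the translation number of the longitude*. In §4 we prove a version for all knots, in which the boundary term is the Sturm index of the family H(θ). In §5 a maximum principle provides the compactness needed for alternating knots.

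## 2. Representations and surgeries

Let G̃ be the universal cover of SL₂ℝ. It acts faithfully on the universal cover ℝ of ℝP¹ = ℝ/ℤ, so it is left-orderable. Its centre is generated by x ↦ x + 1.

The translation number τ: G̃ → ℝ is continuous, conjugation invariant and additive on commuting elements. It is also monotone for the pointwise order on maps of ℝ.

Let R_θ ∈ G̃ be translation by θ/2π. It acts on the hyperbolic plane as a rotation through θ. For 0 < θ < 2π, let 𝓔_θ be its conjugacy class. Let 𝓔₀ be the class of parabolic elements P that have a fixed point on ℝ and satisfy P(x) ≥ x for all x. Each 𝓔_θ projects bijectively to a conjugacy class in SL₂ℝ of trace 2cos(θ/2), and we identify the two.

A **θ-representation** is a homomorphism ρ: π₁(S³∖K) → G̃ with nonabelian image and ρ(μ) ∈ 𝓔_θ. Its projection to SL₂ℝ is irreducible, because elements of 𝓔_θ with a common eigenvector commute. Its **height** is ℓ = τ(ρ(λ)).

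**Lemma 1.** *Let k > 0 and θ\* > 0. Suppose that for every ε > 0 there is a connected family of homomorphisms to G̃, with ρ(μ) ∈ 𝓔_θ and 0 ≤ θ ≤ π, such that:*

* *some member has θ ≥ θ\* and |ℓ| ≤ ε;*
* *some member has θ ≤ ε and ℓ ≥ k − ε;*
* *every member with θ = 0 has ℓ = k.*

*Then S³_r(K) is orderable for every r < k for which it is irreducible.*

*Proof.* By [BRW, Theorem 1.1], an irreducible orientable 3-manifold is orderable if its group has a nontrivial homomorphism to a left-orderable group. For r = 0, use the abelianization.

Otherwise put m = 0 if r < 0, and m = 1 if 0 < r < k. For small ε, the function

$$\ell+r\left(\frac{\theta}{2\pi}-m\right)$$

is negative at the first member and positive at the second. So it vanishes at some member ρ. The third condition gives θ > 0 there. Hence ℓ ≠ 0, and ρ is nonabelian.

Multiply ρ by the central character sending μ to translation by −m. If r = p/q, then μ^pλ^q now has translation number 0. The centralizer of ρ(μ) is conjugate to the group of translations, on which τ is injective. So μ^pλ^q is killed. ∎

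Every surgery in Theorem B is irreducible. The only reducible surgery on a nontrivial alternating knot is 2n-surgery on T(2,n); see [MT], and [G1] for composite knots.

## 3. Two-bridge knots

### 3.1. An angle on the four-punctured sphere

For 0 ≤ θ ≤ π, consider quadruples of matrices P₁,…,P₄ ∈ 𝓔_θ that generate a nonabelian group and satisfy P₁P₂⁻¹P₃P₄⁻¹ = I. Put

$$\kappa=4\sin^2\tfrac\theta2,\quad a=\operatorname{tr}(P_1P_2^{-1})-2,\quad b=\operatorname{tr}(P_2^{-1}P_3)-2,\quad d=2-\operatorname{tr}(P_1P_3).$$

For P, P′ ∈ 𝓔_θ we have tr(P⁻¹P′) ≥ 2, with equality exactly when they commute. Also tr(PP′) + tr(P⁻¹P′) = 4 − κ. Thus a, b ≥ 0, a + b > 0 and d ≥ κ.

When all four boundary traces equal T, Fricke's relation for the four-punctured sphere is

$$x^2+y^2+z^2+xyz=2T^2(x+y+z)+4-4T^2-T^4 .$$

Substituting (x,y,z) = (2+a, 2+b, 2−d) and T² = 4 − κ gives

$$(a+b-d+\kappa)^2=abd. \tag{1}$$

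Since a + b > 0, this forces d > 0. Define

$$\zeta=b-a+2i\,\frac{a+b-d+\kappa}{\sqrt d}.$$

By (1), |ζ| = a + b > 0. Moreover,

$$\zeta\in\mathbb R_{>0}\iff P_1=P_2,\qquad \zeta\in\mathbb R_{<0}\iff P_2=P_3. \tag{2}$$

For θ > 0 this holds because commuting elements of 𝓔_θ are equal.

For θ = 0, let ⟨ , ⟩ be the determinant on ℝ². Write P_i(w) = w + ⟨w,v_i⟩v_i, where v_i ≠ 0 is determined up to sign. Set

$$X=\langle v_1,v_2\rangle,\qquad Z=\langle v_2,v_3\rangle,\qquad Y=\langle v_1,v_3\rangle ,$$

with signs chosen so that Y > 0. Then (a,b,d) = (X²,Z²,Y²). Expanding tr(P₁P₂⁻¹P₃) = 2, and writing v₂ in the basis (v₁,v₃), we get

$$X^2+Z^2-Y^2=XYZ,\qquad \zeta=(Z+iX)^2,\qquad Yv_2=Zv_1+Xv_3. \tag{3}$$

So X = 0 forces v₂ = ±v₁, and Z = 0 forces v₂ = ±v₃. This proves (2).

Define two flows on the space of quadruples:

* T₁^t conjugates P₁ and P₂ by (P₁P₂⁻¹)^t.
* T₂^t conjugates P₂ and P₃ by (P₂⁻¹P₃)^t.

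The matrices being raised to the power t have trace at least 2, so their real powers are defined and continuous. Each flow preserves the product relation. On a given quadruple it either does nothing or conjugates a noncommuting pair, so the group stays nonabelian. The time-one maps are the Artin actions of the full twists s₁² and s₂² in the braid group.

### 3.2. The angle of a knot

By the even continued fraction expansion, every nontrivial two-bridge knot is obtained from a pure four-strand braid

$$s_2^{2n_1}s_1^{2n_2}\cdots s_2^{2n_{2g-1}}s_1^{2n_{2g}},\qquad n_j\ne0,$$

by joining strands (12), (34) at the top and (23), (14) at the bottom.

The knot bounds a plumbing of 2g annuli. Up to a sign fixed by conventions, V + V^T is tridiagonal with diagonal entries 2n_j and adjacent entries ±1. By induction, its j-th pivot has the sign of n_j and absolute value greater than 1. Therefore

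$$\sigma=\varepsilon_1 s,\qquad s=\sum_j\operatorname{sign}n_j ,$$

where ε₁ = ±1 does not depend on the knot.

For u > 0, define γ > β ≥ 0 by γ − β = u and βγ = sin²(θ/2). Put

$$A=\begin{pmatrix}\cos\frac\theta2&-\gamma\\ \beta&\cos\frac\theta2\end{pmatrix},\qquad 
B=\begin{pmatrix}\cos\frac\theta2&-\beta\\ \gamma&\cos\frac\theta2\end{pmatrix}.$$

Then tr(A⁻¹B) = 2 + u². Every noncommuting pair in 𝓔_θ is conjugate to exactly one such pair.

Start at the quadruple (A,A,B,B). Run T₂ for time n₁, then T₁ for time n₂, and so on. Let πΘ(θ,u) be the total change in arg ζ along this path. The function Θ is continuous on [0,π] × (0,∞).

The defining relation of the knot group says that P₂ = P₃ at the end of the path. By (2),

$$(A,B)\text{ defines a }\theta\text{-representation}\iff \Theta(\theta,u)\text{ is an odd integer}. \tag{4}$$

When θ = 0, we start with v₁ = v₂ = √u e₁ and v₃ = √u e₂, and carry these vectors along the flows. Then Y stays positive.

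**Lemma 2 (Sturm count).** *Θ(0,u) → 0 as u → 0, and Θ(0,u) → s as u → ∞.*

*Proof.* As u → 0, all the conjugating matrices tend to I. So (Z+iX)/u → 1 uniformly along the path, which gives the first limit.

For the second limit put Y′ = Y + XZ. By (3), YY′ = X² + Z², so Y′ > 0. The flow T₁ fixes X and the flow T₂ fixes Z. Direct calculation gives

$$T_1: Z\mapsto Z-XY,\qquad T_1^{-1}:Z\mapsto Z+XY',$$
$$T_2:X\mapsto X+ZY',\qquad T_2^{-1}:X\mapsto X-ZY .$$

Let R = (X²+Z²)^{1/2}. Since YY′ = R² and |Y − Y′| = |XZ|, we have max(Y,Y′) ≤ R + |XZ|. Hence

$$\min(Y,Y')\ge \frac{R}{1+\min(|X|,|Z|)}. \tag{5}$$

Set f₀ = 0 and f₁ = u. The j-th stage of the path fixes one of X, Z at the value f_j, and changes the other from f_{j−1} to a value f_{j+1}. The |n_j| unit steps of this stage all move in the same direction. Applying (5) to the first step, we obtain the Sturm recurrence

$$f_{j+1}=f_{j-1}+(-1)^{j-1}\operatorname{sign}(n_j)\,c_jf_j,\qquad c_j\ge\frac{|f_j|}{1+|f_{j-1}|}.$$

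By induction on j, as u → ∞,

$$\frac{|f_j|}{1+|f_{j-1}|}\to\infty,\qquad \frac{f_{j+1}}{f_j}\to(-1)^{j-1}\operatorname{sign}(n_j)\cdot\infty .$$

In an odd stage, Z is fixed and X/Z goes from nearly 0 to nearly sign(n_j)·∞. In an even stage, X is fixed and −Z/X does the same. In both cases the change in arg(Z+iX) tends to sign(n_j)π/2. Since ζ = (Z+iX)², the lemma follows. ∎

**Lemma 3 (angle equals height).** *At every 0-representation, ℓ = ε₂Θ, where ε₂ = ±1 depends only on conventions.*

*Proof.* Let w_i be the product of the elements by which P_i is conjugated along the path, regarded as a word in A and B. Each w_i has exponent sum zero, and w₄ = 1.

In a full twist, the conjugator we use for a strand differs from the meridian it passes under only by a power of that strand's own meridian. Follow the knot along strands 2, 3, 4, 1. This shows that

$$L=w_1^{-1}w_3^{-1}w_2$$

is a longitude. It has exponent sum zero, so L = λ^{ε₂}.

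For P, P′ ∈ 𝓔₀, the element PP′⁻¹ of G̃ moves a fixed point of P′ weakly to the right, and a fixed point of P weakly to the left. So it has a fixed point on ℝ, as does its conjugate P′⁻¹P. Each is therefore the time-one map of the lift of its one-parameter subgroup of SL₂ℝ. Consequently, a fixed point x_i ∈ ℝ of P_i, followed continuously along the path, ends at its image under w_i.

Start with x₁ = x₂ = 0 and x₃ = x₄ = ½. Since d > 0, the matrices P₁ and P₃ never share a fixed point. Applying this to the quadruple (P₂,P₁,P₄,P₃) shows that P₂ and P₄ never do either. Hence, throughout the path,

$$0<x_3-x_1<1,\qquad 0<x_4-x_2<1 .$$

At the end P₂ = P₃ and P₁ = P₄. So x₂ = x₃ + j and x₁ = x₄ + l for some integers j and l. Adding the two inequalities gives −j − l = 1. Thus

$$L(0)=w_1^{-1}(\tfrac12+j)=j-l=2j+1,$$

and τ(L) = 2j + 1.

By (3), arg(Z+iX) is the angle of v₂ measured in the moving, positively oriented frame (v₁,v₃). In this frame x₁, x₃, x₂ become 0, ½, arg(Z+iX)/π. The final value of the argument is therefore (j+½)π, so Θ = 2j + 1. ∎

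To determine ε₁ε₂, take the right-handed trefoil. By Lemmas 2 and 3, it has a 0-representation of height ε₂s/2 = −ε₁ε₂. In its positive diagram, λμ³ is a product of three conjugates of μ, so this height is nonnegative. Hence ε₁ε₂ = −1.

From now on replace Θ by ε₂Θ. Then (4) still holds, and

$$\Theta(0,0^+)=0,\qquad \Theta(0,\infty)=-\sigma,\qquad \ell=\Theta\ \text{ at every 0-representation}. \tag{6}$$

### 3.3. Proof of Theorem A

We recall the signs in h(K) for a two-bridge knot [DR, §17.14]. The irreducible real characters of the four-punctured bridge sphere with boundary traces 2 form an oriented surface. Those extending over the two tangles form oriented curves L₁ and L₂. Each parabolic character of K is counted with the local intersection number of L₁ and L₂. There are finitely many such characters.

All meridians of K are conjugate. So every intersection point lies in the open subset 𝒮 of this surface represented by quadruples in 𝓔₀.

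The function ζ is a global smooth coordinate on 𝒮. Indeed, it determines a, b and XZ smoothly. It then determines Y as the unique positive root of Y² + XZ·Y = a + b. Finally, (a,b,d) determines the character.

In this coordinate, one of the two curves is the negative real axis. The other is the connected curve parametrized by u ∈ (0,∞), with argument ±πΘ(0,u). Thus, up to one overall sign, each local intersection number is the local degree of Θ(0,·).

By (4) and (6), the 0-representations of height k are the solutions of Θ(0,u) = k when k is odd, and there are none when k is even. For odd k, their local degrees sum to sign(−σ) if k lies between 0 and −σ, and to zero otherwise. Therefore

$$\tilde h(K)=\pm\sum_{\substack{0<k<|\sigma|\\ k\text{ odd}}}(t^k+t^{-k}).$$

The value at t = 1 is 2h(K) = −σ [DR, Corollary 16.12]. This fixes the sign. ∎

### 3.4. Proof of Theorem B(1)

Let k = −σ − 1 ≥ 1. The solutions of (4) are zeros of Riley's polynomial [Ri]. This is a polynomial in cos(θ/2) and u². Its leading coefficient in u² is ±1, and its value at (θ,u) = (0,0) is ±1.

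So there are constants U and θ\* > 0 such that no solution has u ≥ U, and no solution has both θ ≤ θ\* and u ≤ θ\*. Two-bridge knots are alternating, so Lemma 5 below shows that no solution has θ = π.

Take 0 < δ < min(θ\*, U) and consider the rectangle [0,π] × [δ,U]. By (6) and continuity, Θ < 1 at the corner (0,δ), and Θ > k on the two sides u = U and θ = π.

The level set Θ = k therefore separates (0,δ) from the opposite corner. A rectangle is unicoherent, so some component of this level set separates these corners. That component meets both of the sides θ = 0 and u = δ.

By (4), this component is a connected family of θ-representations. Its members with θ = 0 have height k, by (6). Its members with u = δ have θ ≥ θ\*. Their heights tend to 0 as δ → 0, since A and B tend uniformly to R_θ. Lemma 1 now applies. ∎

## 4. A Sturm theorem for arbitrary knots

Let K be any knot. Choose a Seifert surface of genus g ≥ 1 whose complement is a handlebody. Let α₁,…,α_{2g} be standard free generators of the surface group. As in [Lin],

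$$\pi_1(S^3\setminus K)=\langle\, \mu,x_1,\dots,x_{2g}\mid \mu\alpha_i^+\mu^{-1}=\alpha_i^-\,\rangle .$$

Here the x_j freely generate the group of the handlebody, and the push-offs α_i^± are words in them. The two push-offs of the boundary are homotopic in the handlebody. So the identity

$$\prod_{i=1}^g[\alpha^+_{2i-1},\alpha^+_{2i}]=\prod_{i=1}^g[\alpha^-_{2i-1},\alpha^-_{2i}] \tag{7}$$

holds in the free group, and this word represents λ^{±1}.

Choose the x_j dual to the α_j under linking. Then the exponent-sum matrices of α⁺ and α⁻ are V and V^T. The matrix J = V − V^T is, up to sign, the standard symplectic matrix.

Identify SL₂ℝ with SU(1,1). Give G̃ the global coordinates (t,b) ∈ ℝ × ℂ lying over

$$\begin{pmatrix}e^{it}\sqrt{1+|b|^2}&b\\ \bar b&e^{-it}\sqrt{1+|b|^2}\end{pmatrix},$$

in such a way that R_θ = (θ/2, 0). Conjugation by R_θ is the linear circle action ω·(t,b) = (t,ωb).

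For 0 < θ < 2π and **x** = (t,b) ∈ G̃^{2g} = ℝ^{2g} × ℂ^{2g}, put

$$\mathbf y^+=\omega\cdot\alpha^+(\mathbf x),\qquad \mathbf y^-=\alpha^-(\mathbf x),\qquad F(\theta,\mathbf x)=\mathbf y^+-\mathbf y^- .$$

The zeros of F are the homomorphisms with μ ↦ R_θ. The abelian one is **x** = 0. All the others are θ-representations, and they have b ≠ 0. Near **x** = 0,

$$F=(Jt,\ (\omega V-V^T)b)+O(|\mathbf x|^2). \tag{8}$$

Define

$$\mathcal R=\{(\theta,0):\Delta(e^{i\theta})=0\},\qquad \mathcal Z=\mathcal R\cup\{(\theta,\mathbf x):F=0,\ \mathbf x\ne0\}.$$

By (8) and the implicit function theorem, 𝒵 is closed in (0,2π) × G̃^{2g}. At a point of ℛ put

$$j(\theta)=\tfrac12\big(\sigma_K(\theta^+)-\sigma_K(\theta^-)\big).$$

**Theorem 4.** *If 𝒞 is a compact, relatively open subset of 𝒵, then*

$$\sum_{(\theta,0)\in\mathcal C}j(\theta)=0 .$$

The proof adds an auxiliary parameter that a conservation law forces to vanish. This device comes from the global bifurcation theory of periodic orbits [AY].

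*Proof.* **Step 1: a conservation law.** For **y** ∈ G̃^{2g}, let N(**y**) be the t-coordinate of ∏[y_{2i−1},y_{2i}]. The function N is invariant under the circle action. So (7) gives N(**y**⁺) = N(**y**⁻) for all (θ,**x**).

Using the Euclidean gradient and real inner product, define the equivariant map

$$E(\theta,\mathbf x)=\int_0^1\nabla N(\mathbf y^-+vF)\,dv .$$

Then

$$\langle F,E\rangle=N(\mathbf y^+)-N(\mathbf y^-)=0. \tag{9}$$

To second order, a commutator is a Lie bracket. Hence the expansion of N at 0 begins with 2∑ Im(b_{2i−1} b̄_{2i}). After replacing N by −N if necessary, this is b\*Qb with Q = iJ⁻¹. Therefore

$$E=(0,\ Q(\omega V+V^T)b)+O(|\mathbf x|^2). \tag{10}$$

On the subspace b = 0, the function N vanishes, and by invariance so does ∇N. So there we have exactly F = (Jt,0) and E = 0.

**Step 2: E ≠ 0 on 𝒞∖ℛ.** At such a point **y**⁺ = **y**⁻ =: **y**, and E = ∇N(**y**). The product of commutators is the image of λ^{±1}. It commutes with R_θ, so it has the form (t₀,0). At that element, the right translate of dt is a nonzero multiple of the Killing pairing with the generator of rotations.

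The right-translated differential of **y** ↦ ∏[y_{2i−1},y_{2i}] has as its image the Killing-orthogonal complement of the infinitesimal centralizer of **y** [Go, §3.7]. Hence E = 0 would imply that every y_i commutes with all the R_θ.

In that case F(θ′,**x**) = 0 for every θ′. The connected set (0,2π) × {**x**} would lie in 𝒵, and therefore in its open and closed subset 𝒞. This contradicts compactness.

**Step 3: a cobordism.** Introduce ν ∈ ℝ and write F + νE = (F₁,F₂) ∈ ℝ^{2g} × ℂ^{2g}. By (9), F + νE vanishes only if F = 0 and νE = 0.

Put b = ϱξ with ϱ ≥ 0 and |ξ| = 1. Since F₂ vanishes when b = 0, the map S = (F₁, F₂/ϱ) extends smoothly to ϱ = 0. By equivariance, S is a section of the oriented bundle ℝ^{2g} ⊕ 𝒪(1)^{2g}, of real rank 6g. Its base is the oriented (6g+1)-manifold with boundary

$$\{(\theta,\nu,t,\varrho,[\xi])\}=(0,2\pi)\times\mathbb R\times\mathbb R^{2g}\times[0,\infty)\times\mathbb{CP}^{2g-1}.$$

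A zero on the boundary ϱ = 0 has t = 0, because J is invertible. By (8) and (10), it satisfies Mξ = 0, where

$$M(\theta,\nu)=(\omega V-V^T)+\nu Q(\omega V+V^T).$$

The quadratic part of (9) shows that the two summands of Mξ are orthogonal. So both vanish, and in particular Δ(ω) = 0. If ν ≠ 0, we would get Vξ = V^Tξ = 0, which is impossible because J is invertible. So ν = 0.

Every zero of S thus lies over a point of 𝒵. By Step 2 and the last paragraph, the zeros over 𝒞 have ν = 0. They form a compact, relatively open part of the zero set.

Perturb S slightly near this part, so that it is transverse to zero both in the interior and on the boundary. The nearby zeros form a compact oriented 1-manifold with boundary in {ϱ = 0}. Its signed number of boundary points is zero. It remains to show that (θ₀,0) ∈ ℛ contributes j(θ₀), up to a sign independent of θ₀.

**Step 4: the Sturm index.** On the boundary the first component of S is Jt. So we may homotope the second component to its value at t = 0, and then discard t. The contribution is the signed number of zeros of Mξ on D × ℂP^{2g−1}, where D is a small rectangle about (θ₀,0) in the (θ,ν)-plane.

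This number is the winding number of det M around ∂D. To see this, perturb M so that it meets the hypersurface det = 0 transversally, at matrices of corank one. Each such matrix has one kernel line. The two local signs agree, since both are given by complex orientations.

Let c = (ω+1)/(ω−1). Direct calculation gives

$$(\bar\omega-1)(\omega V-V^T)=H,\qquad(\bar\omega-1)(\omega V+V^T)=cH+2J .$$

Since QJ = iI, it follows that

$$(\bar\omega-1)M=(I+\nu cQ)H+2i\nu I=(I+\nu cQ)\big(H+2i\nu I+O(\nu^2)\big).$$

The factors ω̄ − 1 and I + νcQ are invertible throughout D. As H is Hermitian, ‖(H+2iνI)⁻¹‖ ≤ 1/(2|ν|). So the error term can be removed by a homotopy through invertible matrices on ∂D.

Let h₁(θ) ≤ … ≤ h_{2g}(θ) be the eigenvalues of H. We need the winding number of ∏(h_m(θ) + 2iν). The m-th factor has winding number

$$\tfrac12\big(\operatorname{sign}h_m(\theta_0^+)-\operatorname{sign}h_m(\theta_0^-)\big).$$

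These numbers sum to j(θ₀). ∎

**Proof of Theorem D.** Since j(θ₀) ≠ 0, Theorem 4 shows that (θ₀,0) is not isolated in 𝒵. As ℛ is finite, this point lies in the closure of the semianalytic set {F = 0, **x** ≠ 0}. The curve selection lemma gives the required path. ∎

## 5. Alternating knots

### 5.1. Compactness

The following estimate replaces the smallness hypothesis of [DR]. The case θ = π also follows from the non-orderability of double branched covers of alternating knots [BGW]. The proof in [BGW] is likewise a maximum principle.

**Lemma 5.** *Let K have an alternating diagram with n crossings, and let ρ be a θ-representation with 0 < θ ≤ π. Let z₁,…,z_n ∈ ℍ² be the fixed points of the Wirtinger generators. Then*

$$\operatorname{dist}(z_1,z_j)\le 2^nC\quad\text{for all }j,\qquad C=\operatorname{artanh}\cos(\theta/2).$$

*In particular, there are no π-representations.*

*Proof.* Since the diagram alternates, each arc j is the over-arc at exactly one crossing. Let i and k be the under-arcs there. Then z_k is obtained by rotating z_i through ±θ about z_j. Let p be the midpoint of the segment from z_i to z_k. The formula for a hyperbolic right triangle gives

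$$\tanh\operatorname{dist}(z_j,p)=\cos(\theta/2)\tanh\operatorname{dist}(z_j,z_i).$$

Hence dist(z_j,p) ≤ C.

Put d_j = dist(z₁,z_j). Distance from z₁ is a convex function, so d_j ≤ ½(d_i + d_k) + C. The nonnegative numbers e_j = max_m d_m − d_j therefore satisfy

$$e_i,\ e_k\le 2e_j+2C .$$

Form a directed graph on the arcs, with edges j → i and j → k at each crossing. It is connected, because consecutive arcs have a common neighbour. Every vertex has two outgoing and two incoming edges. So the graph has an Euler circuit and is strongly connected.

Follow a directed path of length at most n − 1 from a vertex with e_j = 0 to vertex 1. This gives max d_m = e₁ ≤ (2^n − 2)C.

If θ = π then C = 0. All the z_j then coincide, so ρ would be abelian. ∎

Take μ to be the first Wirtinger generator. The x_j of §4 are fixed words in the Wirtinger generators. Each of those maps to the element of 𝓔_θ determined by its fixed point. So Lemma 5, together with Δ(−1) ≠ 0, gives the following for every alternating knot and every θ₁ > 0:

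$$\mathcal Z[\theta_1]:=\mathcal Z\cap\{\theta_1\le\theta\le\pi\}\ \text{ is compact and has no point with }\theta=\pi. \tag{11}$$

**Proof of Theorem C.** Call the given angle θ₁, and suppose there is no θ₁-representation. By (11), 𝒵[θ₁] is then compact and open in 𝒵. Theorem 4 gives σ − σ_K(θ₁) = 0, a contradiction.

If e^{inθ₁} = 1, the resulting SL₂ℝ representation sends μ^n to ±I. For a prime knot, a nonabelian SL₂ℝ representation with this property makes Σ_n(K) orderable [Hu, Theorem 3.1].

Finally, if σ_K is nonconstant, it differs from σ on an open subinterval of (0,π). For all large n this interval contains a multiple of 2π/n. ∎

### 5.2. Positive diagrams

**Lemma 6.** *Let K have a positive alternating diagram. If ρ_i are θ_i-representations with θ_i > 0 and θ_i → 0, then their heights satisfy liminf ℓ_i ≥ 1.*

*Proof.* Let the diagram have n crossings. Reading off the blackboard longitude gives

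$$\lambda\mu^n=m_1m_2\cdots m_n,$$

where m₁,…,m_n are the Wirtinger generators, suitably numbered. Each ρ_i(m_j) moves every point of ℝ to the right. Hence every nonempty ordered subproduct γ of this word satisfies

$$0<\tau(\rho_i(\gamma))\le \ell_i+\frac{n\theta_i}{2\pi}. \tag{12}$$

If the lemma fails, pass to a subsequence with ℓ_i → ℓ_∞ ∈ [0,1). For large i, the translation numbers in (12) lie in (0,1). So each ρ_i(γ) is elliptic, with trace 2cos(πτ(ρ_i(γ))).

The trace of any word is a polynomial in the traces of these ordered subproducts [Ho]. The SL₂ℂ character variety is closed [CS]. So a subsequence of the characters converges to the character of some SL₂ℂ representation ρ_∞, with tr ρ_∞(μ) = 2.

Either ρ_∞ is trivial, or ρ_∞(λ) commutes with a nontrivial unipotent matrix. In both cases 2cos(πℓ_∞) = tr ρ_∞(λ) = ±2. Thus ℓ_∞ = 0. By (12), the traces of all the subproducts tend to 2, so the limit is the trivial character.

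But the trivial character of a knot group is not a limit of irreducible characters. To see this, take a component of the SL₂ℂ representation variety that contains an irreducible representation. Its image in the character variety is closed, and all nonempty fibres have dimension at least 3 [CS, §1]. A representation with trivial character is unipotent, hence abelian, hence determined by the image of μ. Such representations form a set of dimension 2. This contradiction proves the lemma. ∎

**Proof of Theorem B(2).** A nontrivial positive alternating knot has σ < 0 [Mu]. Let θ\* be the least positive angle with Δ(e^{iθ\*}) = 0, and take 0 < δ < θ\*. Then σ_K(δ) = 0.

We claim that some connected subset of the compact space 𝒵[δ] meets both ℛ and {θ = δ}. Suppose not. In a compact metric space, components coincide with quasi-components. So 𝒵[δ] has an open and closed subset 𝒞 that contains ℛ ∩ 𝒵[δ] and misses {θ = δ}. By (11), 𝒞 is compact and open in 𝒵. Its jumps sum to σ/2 ≠ 0, which contradicts Theorem 4.

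This connected set contains an abelian representation, with θ ≥ θ\* and ℓ = 0. It also contains a δ-representation. By Lemma 6, the latter has height at least 1 − ε once δ is small enough. No member has θ = 0. Lemma 1 with k = 1 completes the proof. ∎
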